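\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\germ}{\mathfrak{g}}

\title[Finite presentability is determined by finite quotients]{Finite presentability of metabelian groups\\ is determined by their finite quotients}
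\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated residually finite group is finitely presented if it has the same finite quotients as a finitely presented metabelian group. More precisely, the profinite completion of a finitely generated metabelian group determines its Bieri--Strebel invariant up to linear isomorphism. In the finitely presented case, profinite isomorphisms are moreover regular, apart from the virtually unipotent directions. It follows that Baumslag's group is profinitely rigid in the absolute sense, and that every finitely generated metabelian group embeds in a finitely presented, profinitely rigid one.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec-introduction}

Two finitely generated groups have the same finite quotients exactly when their profinite completions are isomorphic \cite{DFPR}. The \emph{genus} of a finitely generated residually finite group $G$ consists of the isomorphism classes of all finitely generated residually finite groups that have the same finite quotients as $G$. If the genus has a single member, $G$ is called \emph{profinitely rigid}. When rigidity fails, one asks which properties of $G$ are still shared by the whole genus.

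In general, finite presentability is not one of them. Platonov and Tavgen' found a subgroup of a product of two free groups which is finitely generated, is not finitely presented, and has the same finite quotients as the product \cite{PT}. Lubotzky showed that the higher finiteness properties are not determined by finite quotients either \cite{Lub}. Soluble groups behave better. The genus of a polycyclic group consists of polycyclic groups \cite{SW}, and it is finite \cite{GPS}.

Metabelian groups form the first class in which the question has real content. Finitely generated metabelian groups are residually finite, they are often not finitely presented, and their genus can be infinite \cite{Pickel}. Profinite rigidity is known for lamplighter groups \cite{Blachar,NW}, for soluble Baumslag--Solitar groups \cite{Wyk1}, and for free metabelian groups \cite{Wyk2}. Baumslag, Mikhailov and Orr proved that finite presentability of residually nilpotent metabelian groups is invariant under para-equivalence \cite{BMO}. That relation concerns nilpotent quotients, and it presupposes a homomorphism between the discrete groups. For finite quotients, we know of no earlier answer.

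The following example shows the difficulty. The group $\Z[1/6]\rtimes_{2/3}\Z$ is not finitely presented. However, it has the same finite quotients as the Baumslag--Solitar group $\mathrm{BS}(2,3)$, which is not residually finite. So its completion is finitely presented as a profinite group. The obstruction to a finite presentation lies at the primes $2$ and $3$, where the commutator subgroup has no finite quotients at all. Our main result says that the finite quotients nevertheless detect such obstructions.

\begin{theorem}\label{main_fp}
Let $G$ be a finitely presented, virtually metabelian group. Then every finitely generated residually finite group with the same finite quotients as $G$ is finitely presented.
\end{theorem}

The proof goes through the geometric invariant of Bieri and Strebel \cite{BS80}. For metabelian groups, it agrees with the Bieri--Neumann--Strebel invariant $\Sigma^1(G)\subset H^1(G;\R)\setminus\{0\}$ of \cite{BNS}.

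\begin{theorem}\label{main_Sigma}
Let $G_A$ and $G_B$ be finitely generated groups with the same finite quotients. Then there is a linear isomorphism $H^1(G_B;\R)\to H^1(G_A;\R)$, defined over $\Q$, which maps $\Sigma^1(G_B/G_B'')$ onto $\Sigma^1(G_A/G_A'')$. If $G_A'$ and $G_B'$ are nilpotent, it maps $\Sigma^1(G_B)$ onto $\Sigma^1(G_A)$.
\end{theorem}

As another consequence, every member of the genus of a soluble group of type $\FP_\infty$ is of type $\FP_\infty$ (Corollary \ref{FP_infty}).

Earlier profinite results on $\Sigma^1$ concern other classes of groups. Liu matched the fibered cones of hyperbolic $3$--manifolds \cite{Liu}. Hughes and Kielak showed that algebraic fibering is a profinite property among finite products of finitely presented LERF groups \cite{HK}. Both arguments test whether twisted Alexander polynomials vanish. This test cannot distinguish a character from its negative, and the polynomials of $\Z[1/6]\rtimes_{2/3}\Z$ never vanish, although its invariant $\Sigma^1$ is empty. For K\"ahler groups, the profinite invariance of $\Sigma^1$ is due to Hughes, Llosa Isenrich, Py, Stover and Vidussi \cite{HLPSV}. Suciu \cite{Suciu} reproves it in a study of the cohomology jump loci of algebraic varieties, and obtains the invariance of tropical bounds for the $\Sigma$--invariants in that setting.

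Finite presentability also constrains the profinite isomorphisms themselves. For a finitely generated group $G$, put $Q=G/G'$. Let $N\le Q$ be the subgroup of those elements which have a positive power acting unipotently on $G'/G''$. The quotient $Q/N$ is free abelian.

\begin{theorem}\label{main_regular}
Let $G_A$ and $G_B$ be finitely generated groups, and suppose that $G_A/G_A''$ is finitely presented. Then every isomorphism $\widehat{G_A}\to\widehat{G_B}$ induces an isomorphism $\widehat{Q_A/N_A}\to\widehat{Q_B/N_B}$, and the latter is the completion of an isomorphism $Q_A/N_A\to Q_B/N_B$.
\end{theorem}

When $N_A$ is finite, this is regularity in the sense of Boileau and Friedl \cite{BF}. The hypothesis cannot be dropped, because every unit of $\Zh$ is induced by an automorphism of the completion of $\Z\wr\Z$. For principal ideals in one variable, the underlying algebra was developed by Ueki \cite{Ueki}, Liu \cite{Liu_volume} and Hanany \cite{Hanany}. Here we need arbitrary ideals in several variables, in all characteristics at once.

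Using Theorem \ref{main_regular}, we compute the genus of many split metabelian groups (Theorem \ref{genus}). In particular we obtain the following result. Its second assertion strengthens the embedding theorem of Baumslag \cite{Bau73} and Remeslennikov \cite{Rem}.

\begin{theorem}\label{main_rigid}
Baumslag's group $\langle a,s,t\mid [s,t]=[a,a^t]=1,\ a^s=aa^t\rangle$ is profinitely rigid. Every finitely generated metabelian group embeds in a finitely presented metabelian group which is profinitely rigid.
\end{theorem}

We do not know whether Theorem \ref{main_fp} holds for soluble groups of derived length three.

\subsection{Ingredients}
Our starting point is an idea of Liu \cite{Liu}. A profinite isomorphism acts on the abelianization by a matrix $\Phi$ over $\Zh$. The entries of $\Phi$ span a finitely generated subgroup of $\Zh$, the \emph{matrix coefficient module}. A linear functional $\varepsilon$ on this module specializes $\Phi$ to an ordinary matrix $\Phi^\varepsilon$, and one tries to show that $\Phi^\varepsilon$ preserves a polyhedral structure. For Thurston-norm cones, the sign of $\varepsilon$ is immaterial. The Bieri--Strebel invariant is not symmetric, so we adjoin $1$ to the module and require $\varepsilon(1)=1$. The task is then to produce identities which are linear in $1$ and in the entries of $\Phi$, since such identities survive specialization. There are three steps.

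\subsubsection{Detecting cosets with formal germs}
The support of $G'/G''$ is a closed subscheme of an algebraic torus over $\Z$. The matrix $\Phi$ does not act algebraically on the torus, but it matches the formal germs of the two supports, up to a monomial substitution. We show that a smooth germ determines its base point up to finitely many cosets of subtori. In characteristic zero, this is a differential argument in the style of Ax \cite{Ax}. The conclusion is in the spirit of the reconstruction theorems of Bogomolov--Korotiaev--Tschinkel \cite{BKT} and Zilber \cite{Zilber}, which we do not use.

\subsubsection{Profinite correspondence of generic points}
At each closed point of a component of the support, one of those finitely many cosets describes the action of $\Phi$. Kummer theory and the Chebotarev theorem show that a single coset works globally, up to roots of unity. This method comes from the solution of the support problem by Corrales-Rodrig\'a\~nez and Schoof \cite{CS}, which Wykowski applied to Baumslag--Solitar groups \cite{Wyk1}. The outcome is a linear identity of the required kind.

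\subsubsection{Specialization}
A single functional with $\varepsilon(1)=1$ now treats all components of the support simultaneously. It gives an inclusion between the Bieri--Strebel invariants, and a count of components gives equality. For finitely presented groups the cosets are points, and the functionals with $\varepsilon(1)=0$ yield regularity.

\subsection{Organization}
Section \ref{Sec-preliminary} collects background. Sections \ref{Sec-germs} and \ref{Sec-generic} carry out the first two steps. Theorems \ref{main_fp} and \ref{main_Sigma} are proved in Section \ref{Sec-Sigma}, Theorem \ref{main_regular} in Section \ref{Sec-regular}, and Theorem \ref{main_rigid} in Section \ref{Sec-rigid}.

\section{Preliminary}\label{Sec-preliminary}

\subsection{Profinite completions of modules}
Let $Q$ be a finitely generated abelian group, written multiplicatively, and let $Q^k$ be its subgroup of $k$--th powers. The profinite completion $\widehat{\Z Q}$ of the group ring is the inverse limit of the rings $(\Z/k)[Q/Q^k]$, so it depends only on $\widehat{Q}$. It is also the product of the $\mm$--adic completions of $\Z Q$ over all maximal ideals $\mm$. The closure of an ideal of $\Z Q$ is the ideal which it generates in $\widehat{\Z Q}$.

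For a finitely generated $\Z Q$--module $V$, we write $\widehat{V}=\prod_\mm\widehat{V}_\mm$ for the inverse limit of its finite quotient modules. We put
$$I(V)=\sqrt{\Ann_{\Z Q}(V)},\qquad N(V)=\{q\in Q\colon q^k-1\in I(V)\text{ for some }k\ge1\}.$$

\begin{convention}\label{setting}
A \emph{profinite setting of a module pair} $(V_A,V_B,\Phi)$ consists of finitely generated free abelian groups $Q_A,Q_B$, finitely generated modules $V_A,V_B$ over their group rings, and an isomorphism $\Phi\colon\widehat{Q_A}\to\widehat{Q_B}$. We require that there be a continuous $\Phi$--equivariant isomorphism $\widehat{V_A}\to\widehat{V_B}$. We write $I_A=I(V_A)$ and $N_A=N(V_A)$, and likewise for $B$. The induced isomorphism $\widehat{\Z Q_A}\to\widehat{\Z Q_B}$ is also denoted by $\Phi$.
\end{convention}

The triple $(V_B,V_A,\Phi^{-1})$ is then a profinite setting as well.

\begin{lemma}\label{closures}
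In a profinite setting, $\Phi$ maps the closure of $I_A$ onto the closure of $I_B$.
\end{lemma}

\begin{proof}
By flatness, $\Ann(V)$ generates the annihilator of $\widehat{V}_\mm$ in the $\mm$--adic completion of $\Z Q$. The ring $\Z Q/I(V)$ is reduced and excellent, so its completed local rings are reduced \cite[\S32]{Matsumura}. Hence the closure of $I(V)$ is $\prod_\mm\sqrt{\Ann(\widehat{V}_\mm)}$. This description is preserved by $\Phi$, which matches the local factors.
\end{proof}

\begin{lemma}\label{groups_to_modules}
Let $G_A,G_B$ be finitely generated groups. Put $Q_A=G_A/G_A'$ and $V_A=G_A'/G_A''$, and likewise for $B$. An isomorphism $\widehat{G_A}\to\widehat{G_B}$ induces an isomorphism $\Phi\colon\widehat{Q_A}\to\widehat{Q_B}$ and a $\Phi$--equivariant isomorphism $\widehat{V_A}\to\widehat{V_B}$. If $k$ kills the torsion of $Q_A$ and $Q_B$, restriction to $Q_A^k$ and $Q_B^k$ gives a profinite setting.
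\end{lemma}

\begin{proof}
The closures of $G'$ and $G''$ are the first two terms of the closed derived series of $\widehat{G}$. So we may assume that the groups are metabelian. The module $V=G'$ is finitely generated. If $U\le V$ is a submodule of finite index, then $G/U$ is finitely generated and finite-by-abelian, hence residually finite. Thus $V/U$ embeds in a finite quotient of $G$, and the closure of $V$ in $\widehat{G}$ is $\widehat{V}$. For the last assertion, note that a $Q^k$--submodule of finite index contains a $Q$--submodule of finite index, namely the intersection of its finitely many translates.
\end{proof}

In this lemma, the $k$--th power map identifies $Q$ modulo torsion with $Q^k$, compatibly with $\Phi$.

\subsection{Bieri--Strebel invariants}\label{Subsec-BS}
For a finitely generated $\Z Q$--module $V$, let $\Sigma(V)$ be the set of nonzero $\chi\in\Hom(Q,\R)$ such that $V$ is finitely generated over the monoid $\{q\colon\chi(q)\ge0\}$. Let $\Sigma^c(V)$ be its complement among the nonzero characters. The module is \emph{tame} if $\Sigma^c(V)$ contains no pair $\{\chi,-\chi\}$. We quote the following from \cite[Section 2 and Theorem A]{BS80}.

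\begin{theorem}\label{BS_facts}\
\begin{enumerate}
\item A nonzero character $\chi$ lies in $\Sigma(V)$ if and only if $\Ann(V)$ contains an element $1-\lambda$, with $\lambda\in\Z Q$ supported in $\{q\colon\chi(q)>0\}$.
\item The set $\Sigma(V)$ is unchanged when $Q$ is replaced by a subgroup of finite index.
\item An extension of $V$ by $Q$ is a finitely presented group if and only if $V$ is tame.
\end{enumerate}
\end{theorem}

Powers and products of elements $1-\lambda$ as in (1) have the same form. Therefore $\Ann(V)$ may be replaced by $I(V)$ in (1), and $\Sigma^c(V\oplus W)=\Sigma^c(V)\cup\Sigma^c(W)$.

For a finitely generated group $G$, a nonzero character $\chi$ lies in $\Sigma^1(G)$ when $G'$ is finitely generated over a finitely generated submonoid of $\{\chi\ge0\}$. With matching sign conventions, $\Sigma^1(G/G'')=\Sigma(G'/G'')$; see \cite{BNS}. If $G'$ is nilpotent, a subgroup of $G'$ which surjects onto $G'/G''$ is all of $G'$. In that case $\Sigma^1(G)=\Sigma^1(G/G'')$.

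\subsection{Matrix coefficient modules}\label{Subsec-MC}
Let $\Phi$ be as in Convention \ref{setting}. Following \cite[Section 3]{Liu}, let $\MC(\Phi)\subset\Zh$ be the additive group spanned by the entries of $\Phi$, with respect to any bases of $Q_A$ and $Q_B$. Put
$$L=\Z+\MC(\Phi).$$
Since $\Zh$ and $\Zh/\Z$ are torsion-free, $L$ has a basis of the form $1,z_1,\dots,z_r$. In additive notation,
\begin{equation}\label{decomposition}
\Phi=\Phi_0+z_1\Phi_1+\cdots+z_r\Phi_r,\qquad \Phi_i\in\Hom(Q_A,Q_B).
\end{equation}
For $\varepsilon\in\Hom(L,\Z)$, the \emph{specialization} $\Phi^\varepsilon\colon Q_A\to Q_B$ is $\varepsilon(1)\Phi_0+\sum_i\varepsilon(z_i)\Phi_i$.

\begin{lemma}\label{nondegenerate}
There is some $\varepsilon$ with $\varepsilon(1)=1$ for which $\Phi^\varepsilon$ is injective. Its image then has finite index.
\end{lemma}

\begin{proof}
The integral polynomial $\det(\Phi_0+\sum X_i\Phi_i)$ takes a unit value at $(z_1,\dots,z_r)$. So it is a nonzero polynomial, and it is nonzero at some point of $\Z^r$.
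\end{proof}

\section{Detecting cosets with formal germs}\label{Sec-germs}

In this section we show that a smooth formal germ of a subscheme of a torus determines its base point, up to finitely many cosets.

Let $Q$ be free abelian of finite rank and $C$ a commutative ring. The $C$--points of the torus $T_Q$ are the homomorphisms $x\colon Q\to C^\times$, which we extend to ring homomorphisms $\Z Q\to C$. Let $C[[Q]]$ be the completion of $C[Q]$ at its augmentation ideal $\nn$. It is a power series ring, and we write $[q]$ for the image of $q\in Q$. Define
$$\tau_x\colon\Z Q\to C[[Q]],\qquad q\mapsto x(q)[q].$$
The \emph{germ} $\germ_x(I)$ of an ideal $I\subset\Z Q$ at $x$ is the ideal generated by $\tau_x(I)$. Over a field $C$, if $x(I)=0$, then $C[[Q]]/\germ_x(I)$ is the completed local ring of $\mathrm{Spec}(C[Q]/IC[Q])$ at $x$.

Fix free abelian groups $Q_A$ and $Q_B$ with bases $t_1,\dots,t_n$ and $s_1,\dots,s_n$. Suppose either that $C$ is a $\Q$--algebra and $g\in\GL_n(C)$, or that $C$ is a $\Z_\ell$--algebra and $g\in\GL_n(\Z_\ell)$. Binomial series then define a $C$--algebra isomorphism
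$$\sigma_g\colon C[[Q_A]]\to C[[Q_B]],\qquad [t_i]\mapsto\prod_j[s_j]^{g_{ji}}.$$
The two definitions agree when both apply.

Let $I\subset\Z Q_A$ be an ideal and $\Omega$ an algebraically closed field. An \emph{$I$--coset} over $\Omega$ is a pair $(\xi,P)$, where $\xi\colon Q_A\to\Omega^\times$ is a homomorphism and $P$ is a direct summand of $Q_A$, such that every homomorphism $Q_A\to\Omega^\times$ agreeing with $\xi$ on $P$ annihilates $I$.

\begin{theorem}\label{cosets}
Let $\Omega$ be an algebraically closed field of characteristic $p\ge0$. Let $I$ be an ideal of $\Z Q_A$, and let $\bb$ be an ideal of $\Omega[[Q_B]]$ whose quotient is a regular local ring. If $p>0$, fix some $g_0\in\GL_n(\Z_p)$. Then there are finitely many $I$--cosets $(\xi_i,P_i)$ over $\Omega$ with the following property.

Let $\Omega'\supset\Omega$ be algebraically closed, and let $x\colon Q_A\to\Omega'^\times$ satisfy
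$$\sigma_g(\germ_x(I))=\bb\,\Omega'[[Q_B]],$$
where $g\in\GL_n(\Omega')$ if $p=0$, and $g=g_0$ if $p>0$. Then $x$ agrees with $\xi_i$ on $P_i$, for some $i$.
\end{theorem}

We spend the remainder of the section proving this theorem. The following lemma is classical, and is a weak form of \cite[Theorem 3]{Ax}.

\begin{lemma}\label{logarithms}
Let $Y$ be an irreducible variety over an algebraically closed field $\Omega$ of characteristic zero, and let $x$ be a smooth point. Let $t_1,\dots,t_m$ be units on $Y$, multiplicatively independent modulo constants. Put $y_k=\log(t_k/t_k(x))\in\widehat{\mathcal O}_{Y,x}$. Then $1,y_1,\dots,y_m$ are linearly independent over the function field $\Omega(Y)$.
\end{lemma}

\begin{proof}
Otherwise, take a relation $\sum_{k\ge1}a_ky_k=a_0$ with the least positive number of nonzero coefficients on the left, one of them equal to $1$. An $\Omega$--derivation $\partial$ of $\Omega(Y)$ extends to the fraction field of $\widehat{\mathcal O}_{Y,x}$, and $\partial y_k=\partial t_k/t_k$ lies in $\Omega(Y)$. Applying $\partial$ gives a shorter relation. So $a_1,\dots,a_m$ are constants, and $\sum a_k\,dt_k/t_k=da_0$. Taking residues on a normal projective model, we get $\sum a_k\,\mathrm{div}(t_k)=0$. But these divisors are linearly independent over $\Z$, and hence over $\Omega$.
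\end{proof}

We turn to Theorem \ref{cosets}. Let $d$ be the dimension of $\Omega[[Q_B]]/\bb$, let $T$ be the torus $T_{Q_A}$ over $\Omega$, and let $X\subset T$ be the subscheme defined by $I$. Let $U\subset X$ be the open set where $X$ is smooth of dimension $d$. Let $\mathcal G$ be the variety $\GL_n$ if $p=0$, and the single point $g_0$ if $p>0$.

The coefficients of the power series $\sigma_g\tau_x(f)$ are regular functions of $(x,g)$. Hence the conditions
\begin{equation}\label{W_equations}
\sigma_g\tau_x(f)\in\bb+\nn^e\qquad(f\in I,\ e\ge1)
\end{equation}
define a closed subscheme $W\subset U\times\mathcal G$. The ideal $\bb$ is generated by part of a regular system of parameters. So any $x$ as in the theorem is a smooth point of dimension $d$, and $(x,g)$ is an $\Omega'$--point of $W$. Conversely, at an $\Omega$--point $(x,g)$ of $W$, the map $\sigma_g$ induces a surjection between two power series rings in $d$ variables. This is an isomorphism, so
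\begin{equation}\label{germ_equal}
\sigma_g(\germ_x(I))=\bb.
\end{equation}

Let $W_0$ be an irreducible component of $W$, with its reduced structure. Its projection to $U$ lies in a unique irreducible component $Y$ of $X$, which we also take to be reduced. Let $I_Y\subset\Omega[Q_A]$ be the prime ideal of $Y$. At a point $x\in U\cap Y$, the schemes $X$ and $Y$ agree locally. Extending $\tau_x$ linearly over $\Omega$, we therefore have
\begin{equation}\label{germ_Y}
\germ_x(I)=\germ_x(I_Y),\qquad I_Y=\tau_x^{-1}(\germ_x(I)).
\end{equation}
Let $S$ be the reduced identity component of the stabilizer of $Y$ under translations. It is a subtorus of $T$.

\begin{lemma}\label{constant}
The map $W_0\to T/S$ given by $(x,g)\mapsto xS$ is constant.
\end{lemma}

\begin{proof}
Suppose $p>0$. For two $\Omega$--points $(x,g_0)$ and $(x',g_0)$ of $W_0$, the germs at $x$ and $x'$ are equal by (\ref{germ_equal}). Then $x^{-1}Y=x'^{-1}Y$ by (\ref{germ_Y}), so $x'/x$ stabilizes $Y$. The image of $W_0$ in $T/S$ is thus finite. Being irreducible, it is a point.

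Suppose $p=0$. It suffices to show that the differential vanishes at every smooth point $(x,g)$ of $W_0$. The characters which are constant on $Y$ form a direct summand of $Q_A$. A change of basis only multiplies $g$ by a constant matrix, so we may assume that $t_{m+1},\dots,t_n$ generate this summand. Use the coordinates $y_i=\log[t_i]$ on $\Omega[[Q_A]]$, and put $\partial_i=t_i\,\partial/\partial t_i$.

A tangent vector at $(x,g)$ is a point $(x',g')$ of $W_0$ over $\Omega[\delta]/(\delta^2)$. Write $x'(t_i)=x(t_i)(1+\delta b_i)$ and $g'=g(1+\delta a)$, where $a=(a_{ki})$ is a matrix over $\Omega$. For $f\in I$ we compute
$$\sigma_g^{-1}\sigma_{g'}\tau_{x'}(f)=\tau_x(f)+\delta\sum_i\Big(b_i+\sum_ka_{ki}y_k\Big)\tau_x(\partial_if).$$
By (\ref{W_equations}) and (\ref{germ_equal}), the coefficient of $\delta$ lies in $\germ_x(I)$. In other words, the derivation $\sum_i(b_i+\sum_ka_{ki}y_k)\,\partial/\partial y_i$ preserves the ideal $\germ_x(I)=\germ_x(I_Y)$. In $\widehat{\mathcal O}_{Y,x}$ we have $y_k=0$ for $k>m$. Hence for every $f\in I_Y$,
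$$\sum_ib_i\,\partial_if+\sum_{k\le m}\Big(\sum_ia_{ki}\,\partial_if\Big)y_k=0\quad\text{in }\widehat{\mathcal O}_{Y,x}.$$
Lemma \ref{logarithms} now gives $\sum_ib_i\partial_if\in I_Y$. So the invariant vector field $\sum b_i\partial_i$ preserves $I_Y$, and it lies in the Lie algebra of the stabilizer of $Y$. In characteristic zero, this is the Lie algebra of $S$. Thus the tangent vector maps to zero in $T/S$.
\end{proof}

For each of the finitely many components $W_0$, choose an $\Omega$--point $(\xi,g)$, and let $P\le Q_A$ be the group of characters which are trivial on $S$. Since $\xi S\subset Y$, the pair $(\xi,P)$ is an $I$--coset. By Lemma \ref{constant}, for every $\Omega'$--point $(x,g)$ of $W_0$, the point $x$ agrees with $\xi$ on $P$. Theorem \ref{cosets} is now proved.

\section{Profinite correspondence of generic points}\label{Sec-generic}

In this section we obtain the linear identities that will be specialized. A \emph{generic point} of a module $V$ is a ring homomorphism $\eta\colon\Z Q\to\Omega$, whose kernel is a minimal prime over $I(V)$, and where $\Omega$ is an algebraic closure of the fraction field of the image. We write $\mathcal U(\Omega)$ for $\Omega^\times$ modulo roots of unity. This abelian group is torsion-free.

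\begin{theorem}\label{generic}
Let $(V_A,V_B,\Phi)$ be a profinite setting (Convention \ref{setting}), and let $\eta\colon\Z Q_B\to\Omega$ be a generic point of $V_B$. Then there is an $I_A$--coset $(\xi,P)$ over $\Omega$ such that, for all $q\in P$,
$$(\eta\otimes1)(\Phi q)=\xi(q)\otimes1\qquad\text{in }\ \mathcal U(\Omega)\otimes_\Z\Zh.$$
\end{theorem}

\begin{corollary}\label{specialized}
For $(\xi,P)$ as in Theorem \ref{generic}, and for all $\varepsilon\in\Hom(L,\Z)$ and $q\in P$,
$$\eta(\Phi^\varepsilon q)=\xi(q)^{\varepsilon(1)}\qquad\text{in }\ \mathcal U(\Omega).$$
\end{corollary}

\begin{proof}
Both sides of the identity in Theorem \ref{generic} come from $\mathcal U(\Omega)\otimes L$. This group injects into $\mathcal U(\Omega)\otimes\Zh$, because $\mathcal U(\Omega)$ is flat. Apply $1\otimes\varepsilon$.
\end{proof}

The proof of Theorem \ref{generic} needs a local-to-global lemma. Let $D$ be a regular domain which is finitely generated as a ring. The group $D^\times$ is finitely generated \cite[Chapter 2, \S7]{Lang}. So $D^\times\otimes\Zh$ is its profinite completion, and it maps continuously to the profinite group $\widehat{D}_\mm^\times$ for every maximal ideal $\mm$.

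\begin{lemma}\label{Kummer}
Let $E_1,\dots,E_s$ be subsets of $D^\times\otimes\Zh$. Suppose that for every maximal ideal $\mm$, some $E_i$ has trivial image in $\widehat{D}_\mm^\times$. Then some $E_i$ consists of torsion elements.
\end{lemma}

\begin{proof}
Let $K$ be the fraction field of $D$, and $p\ge0$ its characteristic. Write $D^\times=\mu\times\Gamma$, with $\Gamma$ free abelian and $\mu$ finite of order $w$. Since $D$ is normal, $\mu$ contains all roots of unity of $K$. After discarding some sets, we may assume that each $E_i$ has trivial image at some maximal ideal. Suppose that the conclusion fails. Taking $w$--th powers, we find nontrivial elements $e_1,\dots,e_s\in\Gamma\otimes\Zh$, each with trivial image at some maximal ideal, such that at every maximal ideal at least one of them has trivial image.

If $p>0$, we claim that $\Gamma\otimes\Z_p\to\widehat{D}_\mm^\times$ is injective for every $\mm$ (compare \cite{Kisilevsky}). Suppose that $u\in\Gamma$ is a $p$--th power in $\widehat{D}_\mm$. Derivations of $D$ extend to $\widehat{D}_\mm$, so they all kill $u$. Hence $u$ is a $p$--th power in $K$, and by normality in $\Gamma$. It follows that an element of $\Gamma\otimes\Z_p$ which is not a $p$--th power has nontrivial image. As $\widehat{D}_\mm$ is a domain of characteristic $p$, the claim follows. In particular, every $e_i$ has trivial $p$--component.

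Thus, in any characteristic, $e_i$ has a nontrivial $\ell_i$--component for some prime $\ell_i\neq p$. The homomorphisms $\theta\colon\Gamma\to\Z$ whose completion kills this component form a subgroup of infinite index in $\Hom(\Gamma,\Z)$. Choose $\theta$ outside these $s$ subgroups. Then choose $M\ge1$, not divisible by $p$, such that
\begin{equation}\label{choice_M}
w\,\theta(e_i)\not\equiv0\pmod M\qquad(i=1,\dots,s).
\end{equation}

Let $\zeta$ be a primitive $M$--th root of unity, $K_1=K(\zeta)$, and $K_2=K_1(\Gamma^{1/M})$. The kernel of $K^\times/K^{\times M}\to K_1^\times/K_1^{\times M}$ is $H^1(\mathrm{Gal}(K_1/K),\langle\zeta\rangle)$. The Galois group here is abelian, so this kernel is killed by $a-1$ whenever $\zeta\mapsto\zeta^a$ is a Galois automorphism. It is therefore killed by the order of $\langle\zeta\rangle\cap K$, which divides $w$. So if $\gamma\in\Gamma$ is an $M$--th power in $K_1$, then $\gamma^w$ is an $M$--th power in $K$, and by normality in $\Gamma$. Hence the character $\gamma\mapsto\zeta^{w\theta(\gamma)}$ is trivial on $\Gamma\cap K_1^{\times M}$. By Kummer theory there is some $\sigma\in\mathrm{Gal}(K_2/K_1)$ with
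$$\sigma(\gamma^{1/M})=\zeta^{w\theta(\gamma)}\gamma^{1/M}\qquad(\gamma\in\Gamma).$$

Since $\Gamma\ne1$, the ring $D$ has positive dimension. Its normalization in $K_2$ is a Galois cover, \'etale over $D[1/M]$. By the Chebotarev theorem for schemes of finite type over $\Z$ \cite[Theorem 7]{Serre}, $\sigma$ is the Frobenius element of a maximal ideal of this cover, lying over a maximal ideal $\mm\not\ni M$ of $D$. Put $\nu=|D/\mm|$. As $\sigma$ fixes $\zeta$, the integer $M$ divides $\nu-1$. In the residue field we have
$$\gamma^{(\nu-1)/M}=\zeta^{w\theta(\gamma)}$$
for all $\gamma\in\Gamma$, and by continuity for all $\gamma\in\Gamma\otimes\Zh$. By (\ref{choice_M}), no $e_i$ has trivial image at $\mm$. This is a contradiction.
\end{proof}

We now prove Theorem \ref{generic}. Fix bases of $Q_A$ and $Q_B$, and let $\Phi_{(\ell)}\in\GL_n(\Z_\ell)$ be the $\ell$--adic component of the matrix of $\Phi$. Let $p$ be the characteristic of $\Omega$.

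Since $I_B$ is radical, the localization of $\Z Q_B/I_B$ at $\ker\eta$ is a field $K_0$. It is finitely and separably generated over its prime field, so $K_0\otimes_\Z\Omega$ is a regular ring. Thus $\bb=\germ_\eta(I_B)\subset\Omega[[Q_B]]$ has a regular quotient. Apply Theorem \ref{cosets} to $I_A$ and $\bb$, with $g_0=\Phi_{(p)}$ if $p>0$. We get finitely many $I_A$--cosets $(\xi_i,P_i)$. Choose a finitely generated subring $D\subset\Omega$ such that $\eta$ and all the $\xi_i$ take their values on group elements in $D^\times$. After inverting one element, we may assume that $D$ is regular.

Let $\mm$ be a maximal ideal of $D$, with residue characteristic $\ell$, and put $C=\widehat{D}_\mm$. This is a profinite domain and a $\Z_\ell$--algebra. The point $\eta$ extends continuously to $\widehat{\eta}\colon\widehat{Q_B}\to C^\times$. Define
$$x=\widehat{\eta}\circ\Phi|_{Q_A}\colon Q_A\to C^\times.$$
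The rings $C[[Q_A]]$ and $C[[Q_B]]$ are profinite, so $\tau_x$ and $\tau_\eta$ extend continuously to $\widehat{\Z Q_A}$ and $\widehat{\Z Q_B}$. The elements $[s_j]$ lie in the pro--$\ell$ group $1+\nn$. Their profinite powers are therefore given by binomial series in the $\ell$--adic components of the exponents. It follows that
$$\tau_\eta(\Phi t_i)=x(t_i)\prod_j[s_j]^{(\Phi_{(\ell)})_{ji}}=\sigma_{\Phi_{(\ell)}}(\tau_x(t_i)).$$
By continuity, $\tau_\eta\circ\Phi=\sigma_{\Phi_{(\ell)}}\circ\tau_x$ on $\widehat{\Z Q_A}$. Lemma \ref{closures} then gives
\begin{equation}\label{germs_match}
\sigma_{\Phi_{(\ell)}}(\germ_x(I_A))=\germ_\eta(I_B)\qquad\text{in }C[[Q_B]].
\end{equation}

Let $\Omega'$ be an algebraic closure of the fraction field of $C$. Since $\Omega$ is algebraic over the fraction field of $D$, the inclusion $D\subset C$ extends to an embedding $\Omega\subset\Omega'$. If $p>0$, then $\ell=p$. If $p=0$, then $\Z_\ell\subset\Omega'$ and $\Phi_{(\ell)}\in\GL_n(\Omega')$. In both cases (\ref{germs_match}) and Theorem \ref{cosets} show that $x$ agrees with $\xi_i$ on $P_i$ for some $i$. This says that the set
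$$E_i=\{(\xi_i(q)\otimes1)^{-1}\cdot(\eta\otimes1)(\Phi q)\colon q\in P_i\}\subset D^\times\otimes\Zh$$
has trivial image in $C^\times$.

The sets $E_i$ do not depend on $\mm$, and $\mm$ was arbitrary. By Lemma \ref{Kummer}, one of them consists of torsion elements. That set has trivial image in the torsion-free group $\mathcal U(\Omega)\otimes\Zh$, so the corresponding coset is as required. Theorem \ref{generic} is now proved.

\section{Profinite invariance of Bieri--Strebel invariants}\label{Sec-Sigma}

In this section we prove Theorems \ref{main_fp} and \ref{main_Sigma}. They follow from a statement about modules.

\begin{theorem}\label{Sigma_modules}
Let $(V_A,V_B,\Phi)$ be a profinite setting. Suppose that $\varepsilon(1)=1$ and that $F=\Phi^\varepsilon$ is injective. Then the linear isomorphism $\chi\mapsto\chi\circ F$ maps $\Sigma(V_B)$ onto $\Sigma(V_A)$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main_Sigma}]
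Lemma \ref{groups_to_modules} gives a profinite setting, and Lemma \ref{nondegenerate} gives a suitable $\varepsilon$. Passing to $Q_A^k$ and $Q_B^k$ does not change the invariants, by Theorem \ref{BS_facts} (2). Apply Theorem \ref{Sigma_modules} and the identifications at the end of Section \ref{Subsec-BS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_fp}]
Let $H$ be finitely generated and residually finite, with $\widehat{H}\cong\widehat{G}$. Take a metabelian subgroup $G_A\le G$ of finite index. It corresponds to a subgroup $G_B\le H$ of finite index with $\widehat{G_B}\cong\widehat{G_A}$. The group $G_B$ embeds in its completion, so it is metabelian. Since $G_A$ is finitely presented, $G_A'$ is tame. Tameness is preserved by linear isomorphisms, so $G_B'$ is tame by Theorem \ref{main_Sigma}. By Theorem \ref{BS_facts} (3), $G_B$ is finitely presented, and so is $H$.
\end{proof}

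\begin{corollary}\label{FP_infty}
Let $G$ be a soluble group of type $\FP_\infty$. Then every finitely generated residually finite group with the same finite quotients as $G$ is of type $\FP_\infty$.
\end{corollary}

\begin{proof}
A soluble group is of type $\FP_\infty$ if and only if it is constructible, and it is then virtually nilpotent-by-abelian \cite{BB,Kro86,Kro93}. A finitely generated group $G_0$ with $G_0'$ nilpotent is constructible if and only if $\Sigma^c(G_0'/G_0'')$ lies in an open half-space \cite[Theorem 5.2]{BS82}. As in the preceding proof, pass to corresponding subgroups of finite index $G_A$ and $G_B$, with $G_A'$ nilpotent. Then $G_B'$ is nilpotent, because $G_B$ embeds in $\widehat{G_A}$. The half-space condition passes from $G_A$ to $G_B$ by Theorem \ref{main_Sigma}.
\end{proof}

It remains to prove Theorem \ref{Sigma_modules}. We first establish one inclusion between the ideals, and then compare the numbers of their components.

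\begin{lemma}\label{inclusion}
Under the hypotheses of Theorem \ref{Sigma_modules}, there is a subgroup $Q'\le Q_A$ of finite index such that $F(I_A\cap\Z Q')\subset I_B$.
\end{lemma}

\begin{proof}
Let $\eta$ be a generic point of $V_B$, and take $(\xi,P)$ from Theorem \ref{generic}. By Corollary \ref{specialized}, $\xi$ and $\eta\circ F$ agree on $P$ up to roots of unity. Redefine $\xi$ to be $\eta\circ F$ on a complement of $P$. By the definition of an $I_A$--coset, $\xi$ still annihilates $I_A$. Now $\xi$ and $\eta\circ F$ agree on a subgroup $Q_\eta$ of finite index. Therefore $F(I_A\cap\Z Q_\eta)\subset\ker\eta$. The ideal $I_B$ is the intersection of finitely many kernels $\ker\eta$, and we let $Q'$ be the intersection of the corresponding subgroups $Q_\eta$.
\end{proof}

Let $Q$ be free abelian of rank $n$, and let $I\subset\Z Q$ be a radical ideal. Let $c_d(I)$ be the number of minimal primes $\pp$ over $I$ with $\dim(\Z Q/\pp)=d$. We order the vectors $c(I)=(c_{n+1}(I),\dots,c_0(I))$ lexicographically.

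\begin{lemma}\label{counting}\
\begin{enumerate}
\item If $I\subset J$ are radical ideals, then $c(J)\le c(I)$, with equality only if $I=J$.
\item If $Q'\le Q$ has finite index, then $c_d(I\cap\Z Q')\le c_d(I)$ for all $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), suppose that the closed sets defined by $I$ and $J$ have the same components in all dimensions above $d$. A $d$--dimensional component for $J$ lies in none of these, so it is a component for $I$. Hence $c_d(J)\le c_d(I)$, with equality only if the $d$--dimensional components also agree. Now use descending induction on $d$.

For (2), every minimal prime over $I\cap\Z Q'$ is the contraction of a minimal prime over $I$. Contraction preserves the dimension of the quotient, since $\Z Q$ is integral over $\Z Q'$.
\end{proof}

By (2), the vector $c(I_A\cap\Z Q')$ takes a constant value $c_A$ for all finite-index subgroups $Q'$ of some finite-index subgroup of $Q_A$. Define $c_B$ likewise. Choose $Q'$ as in Lemma \ref{inclusion}, so small that $Q'$ and $F(Q')$ realize $c_A$ and $c_B$. In the ring $\Z[F(Q')]$ we have an inclusion of radical ideals
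\begin{equation}\label{ideal_inclusion}
F(I_A\cap\Z Q')\subset I_B\cap\Z[F(Q')].
\end{equation}
By (1), $c_B\le c_A$. The same argument applies to $(V_B,V_A,\Phi^{-1})$, with a specialization supplied by Lemma \ref{nondegenerate}, and gives $c_A\le c_B$. Hence (\ref{ideal_inclusion}) is an equality.

The ideal $I_A\cap\Z Q'$ is the radical of the annihilator of $V_A$ over $\Z Q'$, and similarly for $V_B$. By Theorem \ref{BS_facts} (1) and (2), these ideals determine $\Sigma(V_A)$ and $\Sigma(V_B)$. Theorem \ref{Sigma_modules} is now proved.

\section{Regularity of profinite isomorphisms}\label{Sec-regular}

In this section we prove Theorem \ref{main_regular}. By Lemma \ref{groups_to_modules}, the remark after it, and Theorem \ref{BS_facts}, it is a consequence of the following statement.

\begin{theorem}\label{regular_modules}
Let $(V_A,V_B,\Phi)$ be a profinite setting in which $V_A$ is tame. Then $\Phi$ maps $\widehat{N_A}$ onto $\widehat{N_B}$, and the induced map on the quotients is the completion of an isomorphism $Q_A/N_A\to Q_B/N_B$.
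\end{theorem}

\begin{lemma}\label{no_cosets}
If $V_A$ is tame, then every $I_A$--coset $(\xi,P)$ has $P=Q_A$.
\end{lemma}

\begin{proof}
Otherwise there is a nonzero $\chi\colon Q_A\to\Z$ which vanishes on $P$. For every $c\in\Omega^\times$, the point $q\mapsto\xi(q)c^{\chi(q)}$ annihilates $I_A$. So for every $\sum a_qq\in I_A$, the Laurent polynomial $\sum a_q\xi(q)t^{\chi(q)}$ is zero. If $\lambda$ is supported in $\{\chi>0\}$ or in $\{\chi<0\}$, the polynomial associated with $1-\lambda$ has constant term $1$. Thus $1-\lambda\notin I_A$. By Theorem \ref{BS_facts} (1), both $\chi$ and $-\chi$ lie in $\Sigma^c(V_A)$, contrary to tameness.
\end{proof}

We prove Theorem \ref{regular_modules}. An element of $Q_B$ lies in $N_B$ if and only if every generic point of $V_B$ sends it to a root of unity. Let $\eta$ be a generic point. By Lemma \ref{no_cosets}, Corollary \ref{specialized} applies to all $q\in Q_A$. Let $\varepsilon$ run through the basis dual to $1,z_1,\dots,z_r$. In the notation of (\ref{decomposition}), we obtain
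$$\eta(\Phi_0q)=\xi(q),\qquad\eta(\Phi_iq)=1\quad(i\ge1)\qquad\text{in }\mathcal U(\Omega).$$
As $\eta$ is arbitrary, $\Phi_i(Q_A)\subset N_B$ for $i\ge1$. If $q\in N_A$, then $\xi(q)$ is a root of unity, because $\xi$ annihilates $I_A$. So $\Phi_0(N_A)\subset N_B$ as well. It follows that $\Phi(\widehat{N_A})\subset\widehat{N_B}$, and that the induced map on the quotients is the completion of the homomorphism $Q_A/N_A\to Q_B/N_B$ defined by $\Phi_0$.

The module $V_B$ is tame by Theorem \ref{Sigma_modules}, so the same argument applies to $\Phi^{-1}$. The two resulting homomorphisms are mutually inverse, since their completions are. Theorem \ref{regular_modules} is now proved.

\section{Profinite rigidity}\label{Sec-rigid}

In this section we prove Theorem \ref{main_rigid}, by way of a computation of the genus. The use of invertible modules to produce groups in the same genus goes back to Pickel \cite{Pickel}. Modules with isomorphic completions over a fixed domain are studied by Wykowski \cite{Wyk1}. The new input is Theorem \ref{main_regular}, which identifies the two coefficient rings.

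\begin{theorem}\label{genus}
Let $Q$ be a finitely generated abelian group, and let $R=\Z Q/J$ be a quotient ring. Suppose that
\begin{enumerate}
\item $R$ is tame as a $\Z Q$--module;
\item $N(R)$ is finite;
\item the elements $q-1$, for $q\in Q$, generate the unit ideal of $R$.
\end{enumerate}
Then the genus of the finitely presented group $R\rtimes Q$ consists exactly of the groups $\Lambda\rtimes Q$, where $\Lambda$ is an invertible $R$--module. Moreover, $R\rtimes Q$ is profinitely rigid if and only if $\mathrm{Pic}(R)=0$.
\end{theorem}

\begin{proof}
Let $\Lambda$ be invertible. Then $\widehat{\Lambda}_\mm\cong\widehat{R}_\mm$ for all $\mm$, so $\Lambda\rtimes Q$ and $R\rtimes Q$ both have completion $\widehat{R}\rtimes\widehat{Q}$. They are residually finite by Hall's theorem \cite{Hall}. By (3), their commutator subgroups are $\Lambda$ and $R$. So if the two groups are isomorphic, then $\Lambda$ is a cyclic module, and hence is free over $R$.

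Conversely, let $G_A=R\rtimes Q$, and let $G_B$ belong to its genus. Then $G_B$ is metabelian. We have $Q_A=Q$ and $V_A=R$, and Lemma \ref{groups_to_modules} provides $\Phi\colon\widehat{Q}\to\widehat{Q_B}$. By Theorem \ref{main_regular} and (2), the groups $N_A$ and $N_B$ are the torsion subgroups, and modulo torsion $\Phi$ is the completion of an isomorphism. Now $Q$ is the preimage in $\widehat{Q}$ of its own image modulo torsion, and the same holds for $Q_B$. Hence $\Phi(Q)=Q_B$, and we use $\Phi$ to identify these groups.

Then $\Lambda=G_B'$ is a finitely generated $\Z Q$--module with $\widehat{\Lambda}_\mm\cong\widehat{R}_\mm$ for every maximal ideal $\mm$ of $\Z Q$. By faithful flatness of completion, $\Ann(\Lambda)=J$, and $\Lambda$ is locally free of rank one over $R$. The module $H^2(Q;\Lambda)$ is annihilated both by $J$ and by the augmentation ideal, so it vanishes by (3). Therefore $G_B\cong\Lambda\rtimes Q$.
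\end{proof}

To verify tameness we use the device of Baumslag and Remeslennikov, in the following form. Call a polynomial in $\Z[t]$ \emph{admissible} if it has positive degree and its leading and constant coefficients are $\pm1$.

\begin{lemma}\label{tripod}
Suppose that $Q$ is generated by elements $q_j,u_j$ together with a finite subgroup. Let $V$ be a finite direct sum of finitely generated $\Z Q$--modules. Suppose that for each summand and each $j$, there is an admissible polynomial $f$ such that $u_j-f(q_j)$ annihilates the summand. Then $V$ is tame.
\end{lemma}

\begin{proof}
Let $\chi\in\Sigma^c(V)$, so that $\chi$ lies in $\Sigma^c$ of some summand. Put $(a,b)=(\chi(q_j),\chi(u_j))$. By Theorem \ref{BS_facts} (1), the least $\chi$--value among the terms of $u_j-f(q_j)$ cannot be attained by a single term with coefficient $\pm1$. Hence $b=0$ if $a>0$, and $b\ge0$ if $a=0$, and $b=a\deg f<0$ if $a<0$. If $-\chi$ also lies in $\Sigma^c(V)$, the same sign conditions hold for $(-a,-b)$. This forces $a=b=0$ for every $j$, contradicting $\chi\ne0$.
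\end{proof}

Baumslag's group is $R\rtimes\Z^2$, where $R=\Z[y^{\pm1},(1+y)^{-1}]$, and $t,s$ act by multiplication by $y,1+y$ \cite{Bau72}. The module is tame by Lemma \ref{tripod}. The units $y$ and $1+y$ are multiplicatively independent, and $s-1$ acts as a unit. Since $R$ is a unique factorization domain, Theorem \ref{genus} gives the first assertion of Theorem \ref{main_rigid}.

For the second assertion, call a finitely generated commutative ring \emph{good} if its quotient by the nilradical is a finite product of unique factorization domains. Good rings have trivial Picard group. Goodness is preserved by finite products, by adjoining variables, and by inverting an element.

\begin{lemma}\label{good_ring}
Every finitely generated metabelian group $G$ embeds in $S\rtimes Q_1$, where $Q_1$ is a finitely generated abelian group and $S$ is a good quotient ring of $\Z Q_1$.
\end{lemma}

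\begin{proof}
Put $Q=G/G'$. The Magnus embedding places $G$ in $V\rtimes Q$, for a finitely generated $\Z Q$--module $V$; see \cite{Bau73}. By primary decomposition, $V$ embeds in a finite sum of finitely generated modules $V_i$, each with a single associated prime $\pp_i$.

A finitely generated domain becomes regular after inverting one element, and its class group is then finitely generated (\cite[Chapter 2, \S7]{Lang}, \cite{Kahn}). So there is some $h_i\notin\pp_i$ such that $(\Z Q/\pp_i)[1/h_i]$ is a unique factorization domain. Make $\Z Q/\Ann(V_i)\oplus V_i$ into a ring in which $V_i^2=0$, and invert $h_i$. The result is a good $\Z Q$--algebra. It contains $V_i$, because $h_i$ acts injectively on $V_i$. The product $S_0$ of these algebras is a good $\Z Q$--algebra containing $V$.

Let $a_1,\dots,a_b$ generate the ring $S_0$. Obtain $S$ from $S_0[x_1,\dots,x_b]$ by inverting all $x_j$ and all $x_j+a_j$. These elements are not zero divisors, so $S_0\subset S$. The ring $S$ is good, and it is generated by these $2b$ units and their inverses. Take $Q_1=Q\times\Z^{2b}$, with the new generators acting as these units.
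\end{proof}

Take $S$ and $Q_1$ from Lemma \ref{good_ring}. Write $Q_1=\Theta\times\langle q_1,\dots,q_c\rangle$, where $\Theta$ is finite and the $q_j$ form a free basis of the second factor. Put $f=1+t+\cdots+t^{\ell-1}$, for a prime $\ell$. For a given element of a domain, there is at most one $\ell$ such that $f$ vanishes at that element. The ring $S$ has finitely many associated primes. So we can choose $\ell$ such that none of the $f(q_j)$ is a zero divisor in $S$.

Let $Q_2$ be the product of $Q_1$ with a free abelian group on $q_0,u_0,u_1,\dots,u_c$. Define two good rings,
\begin{align*}
R_0&=\Z\big[y_j^{\pm1},(1-y_j)^{-1}\colon 0\le j\le c\big],\\
R_1&=S\big[y^{\pm1},(1-y)^{-1},f(q_1)^{-1},\dots,f(q_c)^{-1}\big].
\end{align*}
Map $Q_2$ to $R_0^\times$ by killing $\Theta$ and sending $q_j\mapsto y_j$ and $u_j\mapsto1-y_j$. Map $Q_2$ to $R_1^\times$ by the given map on $Q_1$, and by
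$$q_0\mapsto y,\qquad u_0\mapsto(1-y)^2,\qquad u_j\mapsto f(q_j)\quad(j\ge1).$$
The induced maps from $\Z Q_2$ to $R_0$ and to $R_1$ are both surjective. The element $u_0-1+q_0$ vanishes in $R_0$, and it maps to the unit $-y(1-y)$ in $R_1$. So the two kernels are comaximal, and $R=R_0\times R_1$ is a quotient ring of $\Z Q_2$.

We check the hypotheses of Theorem \ref{genus}. The module $R$ is tame by Lemma \ref{tripod}. The units $y_j$ and $1-y_j$ are multiplicatively independent in the domain $R_0$, so $N(R)=\Theta$. The element $q_0-1$ is a unit in both factors. Finally, $R$ is good, so $\mathrm{Pic}(R)=0$. Thus $R\rtimes Q_2$ is finitely presented, metabelian and profinitely rigid. Since $S\subset R_1\subset R$ as $Q_1$--modules, this group contains $S\rtimes Q_1$, and hence $G$. Theorem \ref{main_rigid} is now proved.

\end{document}
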